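\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\W}{\mathcal W}
\newcommand{\iu}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\dx}{\,\mathrm d}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\title{Ideal Weyl points in high-contrast dielectric crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Weyl points are the three-dimensional counterparts of Dirac cones. They are called ideal if they share one frequency and no other Bloch wave has that frequency. We prove that ideal Weyl points exist for the full Maxwell system, in crystals made of a single isotropic, non-magnetic dielectric. We also determine all configurations that can occur: their positions and chiralities are restricted only by time reversal and by the vanishing of the total chirality. Our first result is an asymptotic formula for the subwavelength bands of a crystal of thin high-index rings, in terms of a quasi-periodic inductance matrix. We show that this matrix can approximate any real tight-binding model, and we then pass from approximate to exact cones. Finally, we prove that the corresponding Fermi arcs are present however the crystal is terminated along a coordinate plane.
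\end{abstract}

\noindent\textbf{Mathematics Subject Classification (MSC2020).} 35Q61, 35P15, 35C20, 78A48.

\noindent\textbf{Keywords.} Weyl point, Maxwell's equations, photonic crystal, subwavelength resonance, inductance matrix, Fermi arc.

\section{Introduction}

A photonic crystal is a periodic arrangement of dielectric materials. At a \emph{Weyl point}, two bands of a three-dimensional crystal touch and separate linearly in every direction. Such a point carries a chirality $\pm1$. Points of opposite chirality are expected to be joined by curves of surface waves, called Fermi arcs \cite{WTVS}. These effects can be masked by other bands of the same frequency. One therefore looks for \emph{ideal} Weyl points, which make up an entire isofrequency set.

Photonic Weyl points were found numerically in gyroid crystals by Lu, Fu, Joannopoulos and Solja\v ci\'c \cite{Lu13} and were observed in \cite{Lu15}. Ideal ones were proposed in \cite{WJY} and observed in a metallic structure in \cite{Yang}. For a recent colloidal design, see \cite{GCPR}. These works rest on symmetry arguments, computations and experiments.

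The rigorous theory is well developed in two dimensions. Dirac cones have been established for honeycomb Schr\"odinger operators \cite{FW}, for planar photonic crystals \cite{LWZ,CW,HLL} and for bubbly crystals \cite{AFHLY}. In three dimensions, threefold cones and other degeneracies of Schr\"odinger operators were obtained in \cite{GZZ,DL}. The existence and stability of Weyl points is the subject of a recent preprint of Lyman and Weinstein \cite{LW}. Conical points and Fermi arcs of matrix models are studied in \cite{Drouot,MT,Thiang}. We know of no proof that the three-dimensional Maxwell operator of a dielectric has ideal Weyl points. The difficulty is that this property is global. Every band must be controlled on the whole Brillouin zone, including the two bands that issue from zero frequency.

In this work we solve the existence problem and classify the configurations that occur. By Theorem \ref{main}, a finite set of signed points is the set of ideal Weyl points of a dielectric crystal if and only if it obeys time reversal and the Nielsen--Ninomiya rule \cite{NN}. One dielectric in vacuum suffices, and all the cones can be made round with the same slope. This rests on Theorem \ref{thm:real}, which shows that every real tight-binding model is approximated by an isolated group of Maxwell bands. Theorem \ref{thm:arcs} gives the Fermi arcs.

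Our starting point is the method of Ammari, Fitzpatrick, Hiltunen, Lee and Yu \cite{AFHLY}. They use high contrast to isolate finitely many subwavelength bands and describe these bands by a quasi-periodic capacitance matrix. A separate argument then shows that the cone of the matrix is an exact cone of the crystal. We follow the same plan with an inductance matrix, which has the advantage that its entries can be given either sign. Exactness is obtained from Brouwer's theorem instead of a point symmetry, in the spirit of Colin de Verdi\`ere \cite{CdV}. The description of high-index resonances by divergence-free currents is known from \cite{BBF,ALZ}. Our geometry is a dielectric analogue of magneto-inductive ring arrays \cite{SKRS} placed inside a wire mesh \cite{Pendry}.

Section \ref{sec:setup} describes the crystal and the inductance matrix. In Section \ref{sec:bands} we compute the bands asymptotically and show how to prescribe them. Section \ref{sec:weyl} contains the main theorem, and Section \ref{sec:arcs} treats surface waves. Section \ref{sec:end} records the limits of the method.

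\section{Problem statement and preliminaries}\label{sec:setup}

\subsection{Problem formulation}

Let $Y=[0,1)^3$ and $Y^*=\R^3/2\pi\Z^3$. We represent $\alpha\in Y^*$ in $[-\pi,\pi]^3$ and put $Y^*_\eta=\{|\alpha|\ge\eta\}$. The spaces $L^2_\alpha$ and $H^1_\alpha$ consist of functions or fields with $u(x+m)=e^{\iu\alpha\cdot m}u(x)$ for $m\in\Z^3$. We write $\|\cdot\|$ for the norm of $L^2(Y)$ and $\|\cdot\|_A$ for the $L^2$ norm on a set $A$, taken over one period if $A$ is periodic.

A \emph{permittivity} is a real measurable function bounded above and below by positive constants. For a $\Z^3$-periodic permittivity $\eps$, consider
\begin{equation}\label{eq:max}
\curl(\eps^{-1}\curl H)=\omega^2H,\qquad \dv H=0,\qquad H\in H^1_\alpha .
\end{equation}
Let $\M^\alpha$ be the associated self-adjoint operator. For $\alpha\ne0$ its Bloch frequencies are $0<\omega_1^\alpha\le\omega_2^\alpha\le\cdots$. Complex conjugation gives $\omega_n^{-\alpha}=\omega_n^\alpha$.

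For $\nu\ge1$ we also use the operator
\begin{equation}\label{eq:reg}
\M_\nu^\alpha=\curl\eps^{-1}\curl-\nu\nabla\dv,
\end{equation}
with form domain $H^1_\alpha$. It is the direct sum of $\M^\alpha$ and of $-\nu\Delta$ acting on gradients. After conjugation by $e^{\iu\alpha\cdot x}$, it is an analytic family with compact resolvent. Taking $\nu$ large shows that ordinary perturbation theory applies to each positive Bloch frequency, also at $\alpha=0$.

Suppose that $\omega_*>0$ has multiplicity two at $\alpha_*$. Near $\alpha_*$, choose a smooth frame of the two bands which is orthonormal at $\alpha_*$. In this frame $\M^{\alpha_*+\xi}$ has the matrix
\begin{equation}\label{eq:cone}
\omega_*^2I+v_0(\xi)I+v(\xi)\cdot\sigma+O(|\xi|^2).
\end{equation}
Here $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ are the Pauli matrices, and $v_0:\R^3\to\R$ and $v:\R^3\to\R^3$ are linear. A change of frame composes $v$ with a rotation.

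\begin{definition}
The pair $(\alpha_*,\omega_*)$ is a \emph{Weyl point} (of type I) if $|v_0(\xi)|<|v(\xi)|$ for all $\xi\ne0$. Its \emph{chirality} is $\chi(\alpha_*)=\operatorname{sign}\det v$. We call $\omega_*>0$ an \emph{ideal Weyl frequency} if the set $\W$ of all $\alpha\in Y^*$ at which $\omega_*$ is a Bloch frequency is finite and non-empty, and $(\alpha,\omega_*)$ is a Weyl point for every $\alpha\in\W$.
\end{definition}

We now describe our crystals. Let $\mathcal N$ be the union of the edges of the lattice $\Z^3$. The \emph{scaffold} $S$ is the set of points at distance less than $r$ from $\mathcal N$ in the maximum norm. It consists of square bars that meet in small cubes.

A \emph{ring system} consists of real numbers $b_1,\dots,b_N$ and of smooth, oriented, embedded closed curves $\gamma_1,\dots,\gamma_N\subset\R^3\setminus\mathcal N$. We require the curves $\gamma_j+m$, for $1\le j\le N$ and $m\in\Z^3$, to be pairwise disjoint. A curve may run through several cells. Let $\ell_j$ be the length of $\gamma_j$, and put
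$$\Lambda=\log(1/r),\qquad r_j=r(1+b_j/\Lambda)^{1/2}.$$
Let $D_j$ be the round tube of radius $r_j$ about $\gamma_j$. The crystal is
\begin{equation}\label{eq:crystal}
D=S\cup\bigcup_{j,m}(D_j+m),\qquad
\eps=\begin{cases}1/\delta&\text{in }D,\\ 1&\text{outside }D,\end{cases}\qquad 0<\delta\le r^3 .
\end{equation}
We always take $r$ small. Unless stated otherwise, constants may depend on the ring system but not on $r$, $\delta$ or $\alpha$. They are uniform on compact families of ring systems.

\subsection{Quasi-periodic Green's function}

Let $\Gamma(x)=1/(4\pi|x|)$. For $\alpha\ne0$ put
$$G^\alpha(x)=\sum_{q\in2\pi\Z^3}\frac{e^{\iu(\alpha+q)\cdot x}}{|\alpha+q|^2},\qquad
G_0^\alpha(x)=G^\alpha(x)-\frac{e^{\iu\alpha\cdot x}}{|\alpha|^2}.$$
We use the same symbols for the convolution operators on $L^2_\alpha$. For each $R$,
\begin{equation}\label{eq:ewald}
G_0^\alpha(x)-\sum_{|m|\le R+1}e^{\iu\alpha\cdot m}\Gamma(x-m)
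\quad\text{is smooth for }\alpha\in[-\pi,\pi]^3,\ |x|\le R .
\end{equation}
This follows from Ewald's method: split $|k|^{-2}=\int_0^\infty e^{-t|k|^2}\dx t$ at $t=1$ and apply Poisson summation to the first part.

Put $a=\delta\eps$, so that $a=1$ in $D$ and $a=\delta$ outside. Let $P^\alpha$ be the orthogonal projection onto
$$X^\alpha=\{F\in L^2_\alpha:\dv(\sqrt aF)=0\}.$$
Define
\begin{equation}\label{eq:K}
K^\alpha=\frac2{r^2\Lambda}P^\alpha\sqrt a\,G^\alpha\sqrt a\,P^\alpha,\qquad
\omega_*=\Big(\frac{2\delta}{r^2\Lambda}\Big)^{1/2},
\end{equation}
and define $K_0^\alpha$ in the same way from $G_0^\alpha$. These operators are compact, and $0\le K_0^\alpha\le K^\alpha$.

For $\alpha\neq0$, the map $H\mapsto F=a^{-1/2}\curl H$ is a bijection from the divergence-free fields in $H^1_\alpha$ onto $X^\alpha$. It satisfies
$$\int_Y\eps^{-1}|\curl H|^2=\delta\|F\|^2,\qquad \|H\|^2=\frac{r^2\Lambda}2\langle K^\alpha F,F\rangle .$$
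It therefore conjugates $\omega_*^2(\M^\alpha)^{-1}$ to $K^\alpha|_{X^\alpha}$. The positive eigenvalues of $K^\alpha$, in decreasing order, are
\begin{equation}\label{eq:mu}
\mu_n^\alpha=(\omega_*/\omega_n^\alpha)^2 .
\end{equation}

\subsection{Quasi-periodic inductance matrix}

Near a curve $\gamma$ parametrised by arc length, write $x=\gamma(s)+y$ with $y$ orthogonal to $\tau=\gamma'(s)$. Then
\begin{equation}\label{eq:tube}
\mathrm dx=\kappa\dx s\dx y,\qquad\nabla s=\tau/\kappa,\qquad\kappa=1-\gamma''(s)\cdot y .
\end{equation}
The field $\tau$ is divergence-free and tangent to the boundary of every round tube. Put
$$\varphi_j=(\pi r_j^2\ell_j)^{-1/2}\,1_{D_j}\tau,\qquad
\Phi_j=\sum_me^{\iu\alpha\cdot m}\varphi_j(\cdot-m).$$
The ring currents $\Phi_1,\dots,\Phi_N$ are orthonormal elements of $X^\alpha$.

\begin{lemma}\label{lem:self}
In $D_j$ we have $\Gamma*\varphi_j=\frac12r_j^2\log(1/r_j)\varphi_j+O(r_j)$. Consequently,
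$$\int(\Gamma*\varphi_j)\cdot\varphi_j=\tfrac12r_j^2\big(\log(1/r_j)+b_j'\big),\qquad b'_j=O(1).$$
The constants depend only on the single curve $\gamma_j$, uniformly on compact families of embedded curves.
\end{lemma}

\begin{proof}
Use a parallel normal frame. If two points of the tube have coordinates $(s,y)$ and $(s+u,y')$ with $|u|$ small, their distance is $(u^2+|y-y'|^2)^{1/2}(1+O(r_j+|u|))$. Their tangents differ by $O(|u|)$. Hence, for a small fixed $c$,
$$\Gamma*(1_{D_j}\tau)=\frac1{4\pi}\int_{|y'|<r_j}\int_{|u|<c}\frac{\tau(s)+O(r_j+|u|)}{(u^2+|y-y'|^2)^{1/2}}\dx u\dx y'+O(r_j^2).$$
The right-hand side equals $\frac12r_j^2\log(1/r_j)\tau(s)+O(r_j^2)$.
\end{proof}

We define the \emph{quasi-periodic inductance matrix} by Neumann's formula,
\begin{equation}\label{eq:L}
L^\alpha_{ij}=\frac{2\pi}{\sqrt{\ell_i\ell_j}}\oint_{\gamma_i}\oint_{\gamma_j}(G^\alpha-\delta_{ij}\Gamma)(x-x')\dx x\cdot\mathrm dx' ,
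\end{equation}
where $x\in\gamma_i$ and $x'\in\gamma_j$. Let $L_0^\alpha$ be the matrix obtained from $G_0^\alpha$ in the same way. Then
\begin{equation}\label{eq:p}
L^\alpha_{ij}-L^\alpha_{0,ij}=\overline{p_i}\cdot p_j,\qquad
p_j=\Big(\frac{2\pi}{\ell_j}\Big)^{1/2}\oint_{\gamma_j}\frac{e^{-\iu\alpha\cdot x}-1}{|\alpha|}\dx x .
\end{equation}
The subtraction of $1$ is allowed because $\gamma_j$ is closed. Thus $p_j$ stays bounded as $\alpha\to0$. Finally, put $B=\operatorname{diag}(b_j+b_j')$. This matrix does not depend on $\alpha$.

\section{High-contrast subwavelength bands}\label{sec:bands}

We first show that $N$ isolated bands lie near $\omega_*$ and are governed by $L^\alpha+B$. We then choose the rings so as to prescribe this matrix. The results are Theorems \ref{thm:asym} and \ref{thm:real}.

\subsection{Asymptotic computation of the band structure}

Let $\Phi:\C^N\to X^\alpha$ be the isometry with columns $\Phi_j$. For $J\in L^2_\alpha$ write $\widehat J=\int_Ye^{-\iu\alpha\cdot x}J$.

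\begin{lemma}\label{lem:modes}
The following hold uniformly for $\alpha\ne0$.
\begin{itemize}
\item[(i)] $K_0^\alpha\Phi=\Phi+O(\Lambda^{-1})$.
\item[(ii)] $\Phi^*K^\alpha\Phi=I+\Lambda^{-1}(L^\alpha+B)+O(\Lambda^{-2})$. The same holds with $K_0^\alpha$ and $L_0^\alpha$.
\item[(iii)] There is a two-dimensional space $Z\subset X^\alpha$ of fields supported in $\overline S$ such that $\langle K_0^\alpha F,F\rangle=(4/\pi+O(\Lambda^{-1}))\|F\|^2$ for $F\in Z$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\|\varphi_j\|_{L^1}=O(r)$. By \eqref{eq:ewald} and Lemma \ref{lem:self},
\begin{equation}\label{eq:pot}
G_0^\alpha\Phi_j=\tfrac12r^2\Lambda\Phi_j+O(r)\ \text{ pointwise in }D,\qquad\|G_0^\alpha\Phi_j\|=O(r).
\end{equation}
Since $|D\cap Y|=O(r^2)$ and $\sqrt\delta\le r^{3/2}$, this gives (i).

For (ii), the kernel $(G_0^\alpha-\delta_{ij}\Gamma)(x-x')$ is smooth near $\gamma_i\times\gamma_j$. Replacing $x$ and $x'$ by the nearest points on the curves, and using Lemma \ref{lem:self}, we obtain
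$$\langle G_0^\alpha\Phi_j,\Phi_i\rangle=\tfrac12r_ir_j\big(L^\alpha_{0,ij}+O(r)\big)+\tfrac12\delta_{ij}r^2\big(\Lambda+b_j+b_j'+O(\Lambda^{-1})\big).$$
This is the claim for $K^\alpha_0$. Since $\int\varphi_j=0$, we also have $|\alpha|^{-1}\widehat\Phi_j=2^{-1/2}r_j(p_j+O(r))$. The claim for $K^\alpha$ follows from \eqref{eq:p}.

For (iii), take $c\in\C^3$ satisfying Kirchhoff's law $\sum_k(1-e^{-\iu\alpha_k})c_k=0$. Put $F=c_ke_k$ in the part $r<x_k<1-r$ of the bar along the $k$th axis. In the cube $(-r,r)^3$, let $F_k$ be the affine function of $x_k$ running from $e^{-\iu\alpha_k}c_k$ to $c_k$. Extend $F$ quasi-periodically, and by zero outside $S$. Then $\dv F=0$ and $\|F\|^2=4r^2|c|^2(1+O(r))$.

As in Lemma \ref{lem:self}, the $k$th bar contributes $(4r^2)^2|c_k|^2(\Lambda+O(1))/(2\pi)$ to $\langle G_0^\alpha F,F\rangle$. The cubes and the pairs of distinct bars contribute $O(r^4|c|^2)$, since $(s+s')^{-1}$ is integrable on $(0,1)^2$. Dividing by $r^2\Lambda/2$ proves (iii).
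\end{proof}

The next lemma shows that there are no other modes of comparable frequency.

\begin{lemma}\label{lem:rest}
Let $F\in X^\alpha$ be orthogonal to $\Phi_1,\dots,\Phi_N$, and suppose that $J=\sqrt aF$ satisfies $\widehat J=0$. Then $\langle K^\alpha F,F\rangle\le C\Lambda^{-1}\|F\|^2$.
\end{lemma}

\begin{proof}
Let $\|F\|=1$. Then $\|J\|\le1$, and the norm of $J$ outside $D$ is at most $r^{3/2}$. By a \emph{wire} $T$ we mean a tube $D_j$, or the part $2r<x_k<1-2r$ of the bar along the $k$th axis. Up to translations, the wires and the cube $Q=(-4r,4r)^3$ cover $D$. We use the coordinates \eqref{eq:tube} in each wire.

Let $\zeta(y)$ equal $1$ on the cross-section and vanish outside its double, with $|\nabla\zeta|\le C/r$. Let $u$ be a scalar $H^1$ function on the doubled wire, vanishing at the ends if $T$ is a bar. Testing $\dv J=0$ with $\zeta u$ gives
\begin{equation}\label{eq:test}
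\Big|\int_TJ\cdot\nabla u\Big|\le r^{3/2}\|\nabla(\zeta u)\|_{\R^3}.
\end{equation}

We first show that the flux $I(s)=\int J\cdot\tau\dx y$ through the cross-section is nearly constant. Let $I_T$ be its mean. For $u=u(s)$, \eqref{eq:test} gives $|\int Iu'\dx s|\le Cr^{3/2}\|u\|_{H^1(\mathrm ds)}$. Taking for $u$ a primitive of $\overline{I-I_T}$, we find
\begin{equation}\label{eq:flux}
\|I-I_T\|_{L^2(\mathrm ds)}\le Cr^{3/2}.
\end{equation}
If $T=D_j$, then $\int_TJ\cdot\tau=0$ and $\kappa=1+O(r)$, so $I_T=O(r^2)$.

Now let $v\in H^1_{-\alpha}$ be a vector field, and let $v_T(s)$ be its mean over the cross-section. Then
$$\|v_T\|_{L^2(\mathrm ds)}\le Cr^{-1}\|v\|_D,\qquad\|v_T'\|_{L^2(\mathrm ds)}\le Cr^{-1}\|\nabla v\|_D.$$
Take $u=\psi(s)\,y\cdot v_T(s)$. For a ring, $\psi=1$. For a bar, $\psi$ vanishes at the ends, equals $1$ on $[4r,1-4r]$, and satisfies $|\psi'|\le C/r$. We have
$$\nabla u=\psi\,\big(v_T-(v_T\cdot\tau)\tau/\kappa\big)+\big(y\cdot(\psi v_T)'\big)\tau/\kappa .$$
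Together with Poincar\'e's inequality on the cross-sections, this gives
\begin{align*}
\|v-(v_T\cdot\tau)\tau/\kappa-\nabla u\|_T&\le C\big(r\|\nabla v\|_D+\|v\|_Q\big),\\
\|\nabla(\zeta u)\|_{\R^3}&\le C\big(\|v\|_D+r\|\nabla v\|_D\big).
\end{align*}
Also, $\int_TJ\cdot\tau\,(v_T\cdot\tau)/\kappa=\int I\,v_T\cdot\tau\dx s$. Using \eqref{eq:test} and \eqref{eq:flux}, we conclude that
\begin{equation}\label{eq:pair}
\Big|\int_YJ\cdot v-\sum_{\text{bars }T}I_T\int v_T\cdot\tau\dx s\Big|
\le C\big(r^{3/2}\|v\|+r^{1/2}\|v\|_D+r\|\nabla v\|_D+\|v\|_Q\big).
\end{equation}

Choose $v=e^{-\iu\alpha\cdot x}e_k$. The right-hand side is $O(r^{3/2})$, and $\int_YJ\cdot v=0$ by assumption. Only the $k$th bar contributes to the sum, and its integral has modulus at least $2/\pi-O(r)$. Hence $I_T=O(r^{3/2})$ for each bar. For general $v$, the sum in \eqref{eq:pair} can therefore be absorbed into the right-hand side.

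By H\"older's inequality and the embedding $H^1\subset L^6$, we have $\|v\|_D\le Cr^{2/3}\|v\|_{H^1}$ and $\|v\|_Q\le Cr\|v\|_{H^1}$. Thus $|\int_YJ\cdot v|\le Cr\|v\|_{H^1}$. Finally, take $v=\overline{G^\alpha J}$. Since $\widehat J=0$, we have $\|v\|_{H^1}^2\le C\langle G^\alpha J,J\rangle$. It follows that $\langle G^\alpha J,J\rangle\le Cr^2$.
\end{proof}

To differentiate in $\alpha$, fix a smooth map $\vartheta:\R^3\to\R^3$ such that $\vartheta(x+m)=\vartheta(x)+m$, and $\vartheta=m$ near every curve $\gamma_j+m$. We identify $L^2_\alpha$ with the periodic functions through multiplication by $e^{-\iu\alpha\cdot\vartheta}$. Then $\Phi$ does not depend on $\alpha$.

\begin{lemma}\label{lem:der}
Fix $\eta>0$. In the $C^2(Y^*_\eta)$ norm, $K^\alpha=O(1)$ and $(K^\alpha-I)\Phi=O(\Lambda^{-1})$.
\end{lemma}

\begin{proof}
Here the constants depend on $\eta$. We claim that every scalar $u\in H^1_\alpha$, $\alpha\in Y^*_\eta$, satisfies
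\begin{equation}\label{eq:poinc}
\|u\|_S^2+\delta\|u\|^2\le C\int_Ya|\nabla u|^2 .
\end{equation}
Choose $k$ with $|\alpha_k|\ge\eta/2$. On almost every line in direction $e_k$, quasi-periodicity gives $\sup|u|^2\le C\int_0^1|\partial_ku|^2$. This bounds $\delta\|u\|^2$ and the norm on the $k$th bar. It also gives $\int_{(-r,r)^3}|u|^2\le Cr\|\nabla u\|_S^2$. On each of the other two bars, integration along the bar gives $\int|u|^2\le Cr^{-1}\int_{(-r,r)^3}|u|^2+C\|\nabla u\|_S^2$. This proves \eqref{eq:poinc}.

For periodic $u$ put $A^\alpha u=\sqrt a(\nabla u+\iu u\nabla(\alpha\cdot\vartheta))$. Fix $\alpha_0\in Y^*_\eta$ and give the domain the norm $\|A^{\alpha_0}u\|$, so that $A^{\alpha_0}$ is an isometry. The family $A^\alpha$ is affine in $\alpha$. Since $\nabla\vartheta=0$ on the rings, its derivative is $O(1)$ by \eqref{eq:poinc}. The formula $P^\alpha=I-A^\alpha(A^{\alpha*}A^\alpha)^{-1}A^{\alpha*}$ now shows that the derivatives of $P^\alpha$ at $\alpha_0$ are $O(1)$.

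By \eqref{eq:ewald}, the kernel of $G^\alpha$ and its $\alpha$-derivatives are bounded by $C/\operatorname{dist}(x-x',\Z^3)$. The integral of this bound over one period of $D$ is $O(r^2\Lambda)$. Schur's test bounds $1_DG^\alpha1_D$, $G^\alpha1_D$ and $G^\alpha$, with their derivatives, by $Cr^2\Lambda$, $Cr\Lambda^{1/2}$ and $C$ respectively. As $\delta\le r^3$, we obtain $\sqrt aG^\alpha\sqrt a=O(r^2\Lambda)$ in $C^2$. This gives the first claim.

On $Y^*_\eta$, the estimates \eqref{eq:pot} hold with $G^\alpha$ in place of $G_0^\alpha$. They may be differentiated in $\alpha$, because the only singular term in $D_j$ is $\Gamma*\varphi_j$, which is independent of $\alpha$. Since $P^\alpha\Phi=\Phi$, the second claim follows.
\end{proof}

Let $\lambda_j^\downarrow$ denote the $j$th largest eigenvalue of a Hermitian matrix.

\begin{theorem}\label{thm:asym}
Uniformly for $\alpha\ne0$, we have $\mu_2^\alpha\ge4/\pi-C\Lambda^{-1}$, $\mu_{N+3}^\alpha\le C\Lambda^{-1}$ and
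\begin{equation}\label{eq:two}
\lambda_j^\downarrow(L_0^\alpha+B)-C\Lambda^{-1}\le\Lambda(\mu^\alpha_{j+2}-1)\le\lambda_j^\downarrow(L^\alpha+B)+C\Lambda^{-1},\qquad1\le j\le N .
\end{equation}
On $Y^*_\eta$, the spectral subspace of $\mu_3^\alpha,\dots,\mu_{N+2}^\alpha$ has a smooth orthonormal frame $U$ such that
\begin{equation}\label{eq:eff}
\Lambda(U^*K^\alpha U-I)=L^\alpha+B+O(\Lambda^{-1})\quad\text{in }C^2(Y^*_\eta).
\end{equation}
\end{theorem}

\begin{proof}
We use a standard consequence of the Schur complement formula. If the two diagonal blocks of a self-adjoint operator have spectra a fixed distance apart, then off-diagonal blocks of size $O(\Lambda^{-1})$ move its eigenvalues by $O(\Lambda^{-2})$.

For the lower bounds, compress $K_0^\alpha\le K^\alpha$ to $Z\oplus\operatorname{ran}\Phi$. By Lemma \ref{lem:modes}, the diagonal blocks are $\frac4\pi I+O(\Lambda^{-1})$ and $I+\Lambda^{-1}(L_0^\alpha+B)+O(\Lambda^{-2})$. The off-diagonal blocks are $O(\Lambda^{-1})$. The min--max principle gives the lower bounds.

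For the upper bounds, let $Z'$ be the space of fields $F$ in Lemma \ref{lem:rest}. Since $\dv J=0$ implies $\alpha\cdot\widehat J=0$, the space $\operatorname{ran}\Phi\oplus Z'$ has codimension at most two in $X^\alpha$. Compress $K^\alpha$ to this space. The diagonal blocks are $I+\Lambda^{-1}(L^\alpha+B)+O(\Lambda^{-2})$ and $O(\Lambda^{-1})$. The off-diagonal blocks are $O(\Lambda^{-1})$, because $K^\alpha=K_0^\alpha$ on $Z'$. The $n$th eigenvalue of the compression is at least $\mu^\alpha_{n+2}$, which gives the upper bounds.

It follows that the circle $|z-1|=1/5$ stays away from the spectrum of $K^\alpha$ and encloses exactly $\mu_3^\alpha,\dots,\mu^\alpha_{N+2}$. Let $\Pi$ be the corresponding spectral projection. By Lemma \ref{lem:der},
$$\Pi\Phi-\Phi=\frac1{2\pi\iu}\oint(z-K^\alpha)^{-1}(K^\alpha-I)\Phi\,\frac{\mathrm dz}{z-1}=O(\Lambda^{-1})\quad\text{in }C^2(Y^*_\eta).$$
In the same norm, we therefore have $\Phi^*\Pi\Phi=I+O(\Lambda^{-2})$ and
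$$\Phi^*\Pi(K^\alpha-I)\Phi=\Phi^*(K^\alpha-I)\Phi+O(\Lambda^{-2}).$$
The expansion in Lemma \ref{lem:modes}(ii) holds in $C^2(Y^*_\eta)$, because the kernels that depend on $\alpha$ in its proof are smooth in $\alpha$. Hence \eqref{eq:eff} holds for
\begin{equation}\label{eq:U}
U=\Pi\Phi(\Phi^*\Pi\Phi)^{-1/2}.\qedhere
\end{equation}
\end{proof}

\subsection{Prescribing the asymptotic band structure}

A \emph{real tight-binding model} is a Hermitian $N\times N$ trigonometric polynomial $h(\alpha)=\sum_mh^me^{\iu\alpha\cdot m}$ with $h(-\alpha)=\overline{h(\alpha)}$. Equivalently, the $h^m$ are real and $h^{-m}=(h^m)^T$. In this subsection, $(h_t)$ is a continuous family of such models, of fixed size and bounded degree, indexed by a compact metric space.

\begin{lemma}\label{lem:design}
For all large $w$ there are ring systems, depending continuously on $t$, with the following property. As $w\to\infty$, both $-w^{-1}(L^\alpha+B)$ and $-w^{-1}(L_0^\alpha+B)$ converge to $h_t(\alpha)$ uniformly for $\alpha\ne0$. The first also converges in $C^2(Y^*_\eta)$ for each $\eta>0$. The convergence is uniform in $t$ and in $r\le r_0(w)$.
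\end{lemma}

\begin{proof}
Two wires that run side by side have a large mutual inductance, whose sign is set by their orientations. We use two such contacts, one of each sign, for every coefficient of the model.

A \emph{bond} is a triple $(i,j,m)$ with $(j,m)\ne(i,0)$ and $m$ within the degree bound. We identify it with $(j,i,-m)$. For each bond choose two cubes, labelled $+$ and $-$. All these cubes are disjoint translates of $[-3\rho,3\rho]^3$ inside $(0,1)^3$. In the local coordinates of each cube, place the arcs
$$(s,0,0)\quad\text{and}\quad(s,\psi_0(s)+d\,\psi_1(s),0),\qquad|s|\le3\rho,\quad 0\le d\le\rho .$$
Here $0\le\psi_0\le\rho$ is smooth and vanishes exactly on $[-\rho,\rho]$. The function $\psi_1\in C_c^\infty(-2\rho,2\rho)$ takes values in $[0,1]$ and equals $1$ on $[-\rho,\rho]$. The arcs have the same orientation in the cube $+$ and opposite orientations in the cube $-$. Assign the first arc to $\gamma_i$ and the second to $\gamma_j+m$.

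The complement of $\mathcal N$ and of all translates of the cubes is connected. We can therefore join the arcs assigned to each $\gamma_j$, through this complement, into a smooth oriented closed curve. By general position in dimension three, the joining paths can be chosen to have embedded, disjoint images in $\R^3/\Z^3$. When all the gaps $d$ are positive, the translates of the curves are pairwise disjoint.

Each single curve $\gamma_j$ remains embedded when gaps vanish, since $m\ne0$ for a bond with $i=j$. Hence $b_j'$ and $p_j$ are bounded independently of the gaps, and so are the derivatives of $p_j$ on $Y^*_\eta$.

For $|s|\le2\rho$, the potential of the straight arc at $(s,y,0)$ is $\frac1{2\pi}\log(1/y)+O(1)$. The two arcs in a cube $\pm$ thus contribute
$$\pm\frac1{2\pi}\int_{-2\rho}^{2\rho}\log\frac1{\psi_0+d\,\psi_1}\dx s+O(1)=\pm\frac\rho\pi(1+o(1))\log\frac1d$$
to $\oint_{\gamma_i}\oint_{\gamma_j+m}\Gamma(x-x')\dx x\cdot\mathrm dx'$ as $d\to0$. The equality follows from dominated convergence, since $\psi_0+d\,\psi_1\ge cd$. By \eqref{eq:ewald}, this term enters $L^\alpha_{0,ij}$ with the factor $2\pi(\ell_i\ell_j)^{-1/2}e^{\iu\alpha\cdot m}$. All other contributions to $L_0^\alpha$ are bounded in $C^2$ independently of the gaps.

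For $h=h_t$, now choose $b_j=-wh^0_{jj}$ and
$$\log\frac1{d_\pm}=w\Big(C_0\mp\frac{\sqrt{\ell_i\ell_j}}{4\rho}\,h^m_{ij}\Big).$$
Here the lengths are those at zero gaps, and $C_0$ is so large that the bracket is always at least $1$. The two cubes of a bond then contribute $(-wh^m_{ij}+o(w))e^{\iu\alpha\cdot m}$ to $L^\alpha_{0,ij}$. This proves the lemma.
\end{proof}

\begin{theorem}\label{thm:real}
Let $\lambda_{1,t}(\alpha)\le\dots\le\lambda_{N,t}(\alpha)$ be the eigenvalues of $h_t(\alpha)$, and let $\eta>0$. There are $r,\theta>0$ and ring systems depending continuously on $t$ such that, for every $\delta\le r^3$, the crystals \eqref{eq:crystal} have the following properties. Put $f(\omega)=\theta^{-1}(1-\omega_*^2/\omega^2)$.
\begin{itemize}
\item[(i)] For all $\alpha\ne0$ and $1\le j\le N$,
$$|f(\omega^\alpha_{j+2})-\lambda_{j,t}(\alpha)|\le\eta,\qquad f(\omega_2^\alpha)\le-1/\eta,\qquad f(\omega^\alpha_{N+3})\ge1/\eta .$$
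\item[(ii)] On $Y^*_\eta$, the bands $3,\dots,N+2$ have a smooth frame, orthonormal for the form $\int_Y\eps^{-1}|\curl H|^2$, in which $\M^\alpha$ has the matrix $\omega_*^2(I-\theta\tilde h_t(\alpha))^{-1}$. Here $\tilde h_t$ is Hermitian and $\|\tilde h_t-h_t\|_{C^2(Y^*_\eta)}\le\eta$.
\item[(iii)] The map $t\mapsto\tilde h_t\in C^1(Y^*_\eta)$ is continuous.
\end{itemize}
\end{theorem}

\begin{proof}
First fix $w$ large in Lemma \ref{lem:design}. This gives a compact family of ring systems. Then take $r$ small in Theorem \ref{thm:asym}, and put
$$\theta=w/\Lambda,\qquad\tilde h_t=\theta^{-1}(I-U^*K^\alpha U).$$
By \eqref{eq:mu}, $f(\omega_n^\alpha)=-w^{-1}\Lambda(\mu_n^\alpha-1)$. Statements (i) and (ii) follow.

For (iii), fix $\delta$ and $\alpha$. The coefficient $a\in[\delta,1]$ depends continuously on $t$ in $L^1(Y)$, so multiplication by $\sqrt a$ is strongly continuous. We have $P^\alpha F=F-\sqrt a\nabla u$, where $\dv(a\nabla u)=\dv(\sqrt aF)$. The energy estimate for this equation shows that $P^\alpha$ is strongly continuous. These factors are self-adjoint and $G^\alpha$ is compact, so $K^\alpha$ is norm-continuous in $t$. The map $\Phi$ is also continuous. By \eqref{eq:U}, so is $\tilde h_t(\alpha)$. The uniform $C^2$ bound and the Arzel\`a--Ascoli theorem give (iii).
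\end{proof}

\section{Conical behaviour of the bands at ideal Weyl points}\label{sec:weyl}

Theorem \ref{thm:real} is an approximation. An error of any size could move the cones to different frequencies, and they would then no longer be ideal. In this section we remove the error at the cones and prove our main result.

\begin{theorem}\label{main}
Let $\W\subset Y^*$ be finite and non-empty, and let $\chi:\W\to\{\pm1\}$. The following are equivalent.
\begin{itemize}
\item[(a)] Some periodic permittivity has an ideal Weyl frequency with Weyl points $\W$ and chiralities $\chi$.
\item[(b)] We have $\sum_\W\chi=0$, and every $\alpha\in\W$ satisfies $-\alpha\in\W$, $-\alpha\ne\alpha$ and $\chi(-\alpha)=\chi(\alpha)$.
\end{itemize}
If (b) holds, then for every sufficiently small $\delta$ the permittivity can be chosen of the form \eqref{eq:crystal}, with two rings per period. Moreover, it can be chosen so that near every $\alpha_*\in\W$,
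\begin{align*}
\omega_3^\alpha&=\omega_*-\lambda|\alpha-\alpha_*|+O(|\alpha-\alpha_*|^2),\\
\omega_4^\alpha&=\omega_*+\lambda|\alpha-\alpha_*|+O(|\alpha-\alpha_*|^2).
\end{align*}
The frequency $\omega_*$ and the slope $\lambda>0$ are the same at all points of $\W$, and both are proportional to $\sqrt\delta$.
\end{theorem}

In particular, the possible numbers of ideal Weyl points are exactly $4,8,12,\dots$.

\subsection{Preliminary lemmas}

Suppose that a periodic permittivity has an ideal Weyl frequency $\omega_*$. The solutions of \eqref{eq:max} with $\omega<\omega_*$ span a vector bundle $E$ of finite rank over $Y^*\setminus(\W\cup\{0\})$. The first lemma is the classical argument of \cite{NN}, adapted to the singularity of Maxwell's equations at zero frequency.

\begin{lemma}\label{lem:nec}
With a suitable sign convention, $E$ has Chern number $\chi(\alpha_*)$ on a small sphere about $\alpha_*\in\W$, and Chern number zero on a small sphere about $0$. Moreover, (a) implies (b).
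\end{lemma}

\begin{proof}
Complex conjugation takes a frame near $\alpha_*$ to a frame near $-\alpha_*$. In \eqref{eq:cone}, it replaces $(v_1,v_2,v_3)$ by $(-v_1,v_2,-v_3)$. Hence $\W=-\W$ and $\chi$ is even. If $\alpha_*=-\alpha_*$, we may choose the frame to be real at $\alpha_*$. Then $v_1=v_3=0$, which is impossible at a Weyl point. In particular, $0\notin\W$.

On a small sphere about $\alpha_*$, the bundle $E$ is the sum of a bundle that extends over the ball and of the lower eigenline of \eqref{eq:cone}. This line is homotopic to the negative eigenline of $v(\xi)\cdot\sigma$. The latter is the pullback of the Hopf bundle by a map of degree $\chi(\alpha_*)$.

Near $\alpha=0$ we use \eqref{eq:reg} with $\nu$ large. The spectral subspace of $\M_\nu^\alpha$ below $\omega_*^2$ is continuous on a whole ball about $0$. For $\alpha\neq0$ it equals $E\oplus\C\,\alpha e^{\iu\alpha\cdot x}$. The second summand is trivial on the sphere, so $E$ has Chern number zero there. Stokes' theorem now gives $\sum_\W\chi=0$.
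\end{proof}

\begin{lemma}\label{lem:model}
Assume (b). We can write $\W=\{\pm\alpha^{(1)},\dots,\pm\alpha^{(p)}\}$ and find a smooth map $g:Y^*\to\R^3$, with zero set $\W$, such that
$$g(-\alpha)=(g_1,-g_2,g_3)(\alpha),\qquad g(\alpha)=\chi(\alpha^{(l)})(\alpha-\alpha^{(l)})\ \text{ near }\alpha^{(l)} .$$
\end{lemma}

\begin{proof}
Remove from $Y^*$ the eight points with $\alpha=-\alpha$. The quotient by $\alpha\mapsto-\alpha$ is a connected $3$-manifold. Choose an embedded closed ball in it whose interior contains the image of $\W$. Lift it to a ball $\Omega\subset Y^*$, so that $\Omega\cap(-\Omega)=\emptyset$. Let the $\alpha^{(l)}$ be the points of $\W$ in $\Omega$. Their chiralities sum to zero.

Prescribe $g$ near the $\alpha^{(l)}$ as stated, and put $g=(1,0,0)$ near $\partial\Omega$. The local degrees sum to zero. By Hopf's extension theorem, $g$ extends smoothly to $\Omega$ without further zeros. Define $g$ on $-\Omega$ by the required symmetry, and put $g=(1,0,0)$ elsewhere.
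\end{proof}

\subsection{Proof of Theorem \ref{main}}

It remains to construct the crystal when (b) holds. Put $h=g\cdot\sigma$, with $g$ from Lemma \ref{lem:model}. Then $h(-\alpha)=\overline{h(\alpha)}$, and the eigenvalues of $h$ are $\pm|g|$. At each point of $\W$, the differential of $g$ is orthogonal with determinant $\chi$. Hence
\begin{equation}\label{eq:g}
|g(\alpha)|\ge c\operatorname{dist}(\alpha,\W)\quad\text{for some }c>0 .
\end{equation}

For a Hermitian $2\times2$ matrix function $u$, let $\mathcal Ju$ be the list of its values and first derivatives at $\alpha^{(1)},\dots,\alpha^{(p)}$. These lists form a finite-dimensional real vector space $V$. We norm it so that $|\mathcal Ju|\le\|u\|_{C^1}$.

The $2p$ points of $\W$ are distinct. By Hermite interpolation, every $t\in V$ equals $\mathcal Ju$ for a Hermitian trigonometric polynomial $u$ whose values and first derivatives vanish at the points $-\alpha^{(l)}$. Then $u(\alpha)+\overline{u(-\alpha)}$ is a real tight-binding model with the same list. There is thus a linear map $\mathcal E$ from $V$ to real tight-binding models with $\mathcal{JE}t=t$.

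Fix disjoint closed balls about the points of $\W$, none containing $0$. Let $\eta$ be so small that they lie in $Y^*_\eta$. Choose a symmetric Fourier partial sum $h_0$ of $h$ with $\|h_0-h\|_{C^1}\le\eta$. Apply Theorem \ref{thm:real} to the family
$$h_t=h_0+\mathcal Et,\qquad|t|\le2\eta,$$
and fix any $\delta\le r^3$. The map
$$t\longmapsto t-\mathcal J(\tilde h_t-h)=-\mathcal J(\tilde h_t-h_t)-\mathcal J(h_0-h)$$
is continuous and sends the ball $|t|\le2\eta$ into itself. By Brouwer's theorem it has a fixed point. We take the corresponding crystal and write $\tilde h=\tilde h_t$. Then
\begin{equation}\label{eq:exact}
\mathcal J\tilde h=\mathcal Jh,\qquad\|\tilde h-h\|_{C^1(Y^*_\eta)}+\|h_t-h\|_{C^1(Y^*)}\le C\eta,
\end{equation}
where $C$ does not depend on $\eta$.

In particular, $\tilde h(\alpha^{(l)})=0$, so $\omega_3^\alpha=\omega_4^\alpha=\omega_*$ at $\alpha^{(l)}$. The band functions are even, so the same holds at $-\alpha^{(l)}$. Thus $\tilde h=0$ on all of $\W$. By Theorem \ref{thm:real}(i), no other band reaches $\omega_*$.

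We check that the third and fourth bands do not reach $\omega_*$ elsewhere. In the chosen balls, \eqref{eq:exact} gives $|\tilde h-h|\le C\eta\operatorname{dist}(\alpha,\W)$. If $\eta$ is small, \eqref{eq:g} shows that $\tilde h$ is invertible there, except at the centres. For $\alpha\ne0$ outside the balls, Theorem \ref{thm:real}(i) and \eqref{eq:g} give $f(\omega_3^\alpha)\le-c'$ and $f(\omega_4^\alpha)\ge c'$ with a fixed $c'>0$. For these $\alpha$, a fixed interval about $\omega_*$ contains no Bloch frequency. By continuity of the positive Bloch frequencies, $\omega_*$ is not a Bloch frequency at $\alpha=0$ either.

At $\alpha_*\in\W$, the frame of Theorem \ref{thm:real}(ii) consists of eigenfields with the same eigenvalue. It is therefore orthonormal in $L^2$ up to a common factor. The linear term in \eqref{eq:cone} is $\theta\omega_*^2\,\mathrm d\tilde h(\xi)$, and $\mathrm d\tilde h$ lies within $C\eta$ of $\mathrm dg\cdot\sigma$. For small $\eta$, the pair $(\alpha_*,\omega_*)$ is thus a Weyl point of chirality $\chi(\alpha_*)$. This proves (a).

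Finally, \eqref{eq:exact} shows that $\tilde h(\alpha^{(l)}+\xi)$ has eigenvalues $\pm|\xi|+O(|\xi|^2)$. Since $f'(\omega_*)=2/(\theta\omega_*)$, the stated expansions hold at $\alpha^{(l)}$ with $\lambda=\theta\omega_*/2$. By evenness they hold at $-\alpha^{(l)}$. The numbers $r$ and $\theta$ do not depend on $\delta$, so \eqref{eq:K} gives the last assertion. \qed

\section{Fermi arcs}\label{sec:arcs}

Let $\eps$ be any periodic permittivity with an ideal Weyl frequency $\omega_*$. A \emph{termination} is a permittivity $\eps^\sharp$, $1$-periodic in $x_1$ and $x_2$, which for some $R$ equals $\eps$ when $x_3>R$ and equals $1$ when $x_3<-R$. It is arbitrary in between.

Let $\operatorname{pr}:Y^*\to\mathbb T^2=\R^2/2\pi\Z^2$ be the projection onto the first two components. Let $\mathcal D=\{\beta\in\mathbb T^2:|\beta|\le\omega_*\}$ be the set of quasi-momenta at which waves propagate in the vacuum. A \emph{surface wave} at $\beta$ is a non-zero, $\beta$-quasi-periodic solution of Maxwell's equations with permittivity $\eps^\sharp$ and frequency $\omega_*$ that is square integrable on $(0,1)^2\times\R$. Let $\mathcal F$ be the set of $\beta\notin\mathcal D\cup\operatorname{pr}\W$ at which a surface wave exists.

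\begin{theorem}\label{thm:arcs}
For every termination, the set $\mathcal G=\mathcal F\cup\mathcal D\cup\operatorname{pr}\W$ is compact, and each of its connected components $\mathcal C$ satisfies
$$\sum_{\alpha\in\W,\ \operatorname{pr}\alpha\in\mathcal C}\chi(\alpha)=0 .$$
In particular, a point of $\operatorname{pr}\W$ with non-zero total chirality is connected within $\mathcal G$ to one whose total chirality has the opposite sign.
\end{theorem}

We follow the slicing argument of \cite{WTVS,Thiang}. We use the bulk--edge index theorem for Toeplitz operators in the following form \cite{KRS,PS}. Let $\Pi(\beta,k)$, $(\beta,k)\in S^1\times S^1$, be a continuous family of finite-rank orthogonal projections on a Hilbert space $\mathcal H$. Let $\widehat\Pi(\beta)$ be the convolution operator on $\ell^2(\Z;\mathcal H)$ with symbol $\Pi(\beta,\cdot)$, and let $1_+$ be the restriction to the non-negative integers. Then the spectral flow of the loop $1_+\widehat\Pi(\beta)1_+-\frac12$ equals, up to sign, the Chern number of $\operatorname{ran}\Pi$. The theorem is usually stated for $\dim\mathcal H<\infty$. The general case follows because the family is norm-close, and hence homotopic, to one acting in a fixed finite-dimensional subspace.

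\begin{proof}
Consider the operators \eqref{eq:reg} with $\nu=1$ on $\beta$-quasi-periodic fields in $L^2((0,1)^2\times\R)=\ell^2(\Z;L^2(Y))$. Let $R_\sharp$, $R_+$ and $R_-$ be their resolvents at $-1$, for the permittivities $\eps^\sharp$, $\eps$ and $1$ respectively. These map boundedly into $H^1$. They are norm-continuous in $\beta$, as one sees by conjugating with $e^{\iu\beta\cdot(x_1,x_2)}$.

Let $\psi(x_3)$ be smooth, supported in $x_3>R$, and equal to $1$ for large $x_3$. For $u=R_+F$ and $u'=R_\sharp F'$, the weak formulations show that
$$\langle(R_\sharp\psi-\psi R_+)F,F'\rangle=\langle F,\psi u'\rangle-\langle\psi u,F'\rangle$$
is a sum of integrals, each containing $\nabla\psi$ and a derivative of only one of $u$ and $u'$. By Rellich's theorem, $R_\sharp\psi-\psi R_+$ is compact. The same argument applies on the vacuum side, and to the commutators of $R_\pm$ with such cutoffs. A resolvent multiplied by the indicator of a bounded slab is also compact.

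Put $1_-=I-1_+$. We have shown that, modulo compact operators, $1_+$ commutes with $R_\pm$ and $R_\sharp=1_+R_+1_++1_-R_-1_-$. Polynomial approximation gives, for every continuous function $\phi$,
\begin{equation}\label{eq:calkin}
\phi(R_\sharp)=1_+\phi(R_+)1_++1_-\phi(R_-)1_-+\text{compact}.
\end{equation}

Let $\beta\notin\mathcal D\cup\operatorname{pr}\W$. The vacuum operator has spectrum strictly above $\omega_*^2$, and so do the restrictions of all three operators to gradients. The bulk operator has a gap at $\omega_*^2$. By \eqref{eq:calkin}, $\omega_*^2$ is not in the essential spectrum of the terminated operator. It is therefore in the spectrum exactly when $\beta\in\mathcal F$. By norm continuity, the complement of $\mathcal G$ is open.

Take a loop $c$ in this complement. Along it, the spectral projections $\Pi_\sharp(\beta)$ of the terminated operator below $\omega_*^2$ are norm-continuous. By \eqref{eq:calkin}, they differ by compact operators from $1_+\widehat\Pi(\beta)1_+$, where $\Pi(\beta,k)$ is the projection onto the fibre of $E$. The operators $\Pi_\sharp(\beta)-\frac12$ are invertible, so their spectral flow is zero. The spectral flow of a loop is unchanged by continuous compact perturbations. Hence $E$ has Chern number zero on $c\times S^1$.

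Now let $\mathcal C$ be a component of $\mathcal G$. Since $\mathcal G$ is compact, there is a relatively open and closed set $\mathcal C'\supset\mathcal C$ that avoids the finite set $\operatorname{pr}\W\setminus\mathcal C$. Choose a smoothly bounded open set $\mathcal U\subset\mathbb T^2$ with $\mathcal U\cap\mathcal G=\mathcal C'$ and $\partial\mathcal U\cap\mathcal G=\emptyset$. The Chern number of $E$ on $\partial\mathcal U\times S^1$ is zero. By Stokes' theorem and Lemma \ref{lem:nec}, it equals the sum of the chiralities over $\mathcal C$.
\end{proof}

For example, apply Theorem \ref{main} with chirality $+1$ at $(\pm\pi/2,0,0)$ and chirality $-1$ at $(0,\pm\pi/2,0)$. For small $\delta$, the four projections lie outside $\mathcal D$. For every termination, every small circle about each of them then contains the quasi-momentum of a surface wave.

\section{Concluding remarks}\label{sec:end}

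We have shown that a single non-magnetic dielectric can produce every configuration of ideal Weyl points allowed by time reversal and by the Nielsen--Ninomiya rule, together with the associated surface waves. Theorem \ref{thm:real} is not specific to Weyl points. With $N=1$, for instance, it gives an isolated band which, after rescaling, approximates any continuous even function on the Brillouin zone.

The construction needs very thin wires and a very large contrast, because the asymptotic errors decay only logarithmically. It does not cover the gyroids of \cite{Lu13} at realistic refractive indices. Theorem \ref{thm:arcs} produces connected sets of surface waves, but does not show that they are smooth curves or that they avoid the disc $\mathcal D$.

\end{document}
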